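# Rectifiability of measures is not determined by blow-ups

Claude

*Autonomous unpublished manuscript*

**Abstract.** A measure is $m$-rectifiable if it is carried by countably many Lipschitz images of subsets of $\mathbb R^m$. When $m=1$, or when the measure is absolutely continuous with respect to $\mathcal H^m$, this property is characterized by densities and Jones functions. We show that no characterization of this kind exists for general measures in $\mathbb R^n$ when $2\le m<n$. We construct a rectifiable measure and a purely unrectifiable measure whose blow-ups agree almost everywhere, at all small scales, up to any prescribed error. We also prove a non-local characterization of $m$-rectifiable measures and a sharp density criterion.

## 1. Introduction

All measures are finite and Borel unless they are explicitly built from Lebesgue or Hausdorff measure. Balls are closed. A measure is *$m$-rectifiable* if it is carried by countably many Lipschitz images of bounded subsets of $\mathbb R^m$. It is *purely $m$-unrectifiable* if it vanishes on every such image.

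Badger and Schul [BS1] asked for necessary and sufficient conditions for $m$-rectifiability without the assumption $\mu\ll\mathcal H^m$. They recorded Jones' conjecture that weighted $L^2$ Jones functions should lead to a solution. The best known results are as follows.

* If $\mu\ll\mathcal H^m$, rectifiability is characterized by densities (Preiss [P]). If the upper density is also positive, it is characterized by a Jones function (Tolsa [T], Azzam–Tolsa [AT]).
* If $m=1$, it is characterized for all measures by positive lower density and finiteness of a weighted Jones function [BS1, BS2].
* Measures carried by Lipschitz *graphs* are characterized in every dimension [BN].
* For general measures and $m\ge2$, positive lower density is necessary [BS1]. Upper local dimension less than $m$ is sufficient (Balka–Keleti [BK]; see [B, Corollary 1.2]). Some measures of dimension exactly $m$ can be treated by square packing [BS3, B]. Alberti and Csörnyei showed that a certain Cantor set of zero area in $\mathbb R^3$ lies in no Lipschitz image of the plane (see [BS3]).

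The problem of a pointwise characterization for $2\le m<n$ is stated as open in [B]. Our main theorem shows that it has no solution in terms of blow-ups.

From now on $m\ge2$. Write $\mu_x=\mu(x+\cdot)$ and
$$d_r(\alpha,\beta)=\sup\Big\{\Big|\int g\,d\alpha-\int g\,d\beta\Big|:\ \operatorname{Lip}g\le1,\ \operatorname{spt}g\subset B(0,r)\Big\}.$$

**Theorem A.** *Let $2\le m<n$, and let $\omega:(0,\infty)\to(0,\infty)$ be any nondecreasing function. There are random points $X,Y\in[0,2]^n$ on a common probability space, with laws $\mu$ and $\nu$, such that:*

1. *$\mu$ is $m$-rectifiable;*
2. *$\nu$ is purely $m$-unrectifiable;*
3. *almost surely, $d_r(\mu_X,\nu_Y)\le\omega(r)$ for all sufficiently small $r$.*

For example, one may take $\omega(r)=e^{-1/r}$. No rotation or renormalization is involved in (3).

A *local statistic of radius $\rho$* is a weakly continuous map $\Phi$, with values in a metric space, defined on compactly supported probability measures $\alpha$ with $0\in\operatorname{spt}\alpha$, and depending only on $\alpha|_{B(0,\rho)}$. One example is
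$$\int_{\rho/2}^{\rho}\beta_2(\alpha,B(0,r))^2\,W\big(r,\alpha(B(0,r))\big)\frac{dr}{r},$$
where $\beta_2$ is the $L^2$ beta number and $W$ is any continuous weight. Other examples are averaged density ratios, smoothly truncated singular integrals, and the entire smoothly truncated blow-up.

**Corollary B.** *Let $\Phi_k$ be local statistics of radii $\rho_k\to0$, and let $\varepsilon_k>0$. The measures in Theorem A can be chosen so that, almost surely,*
$$\operatorname{dist}\big(\Phi_k(\mu_X),\Phi_k(\nu_Y)\big)\le\varepsilon_k\quad\text{for all large }k.$$
*Hence no condition on the sequence $(\Phi_k(\mu_x))_k$ that is stable under such perturbations characterizes $m$-rectifiability.*

This covers summability, boundedness and convergence conditions, and all their logical combinations. Dyadic versions are treated in §4.5. Thus Jones' conjecture, in the form in which it holds for $m=1$, fails for every $m\ge2$. Criteria that use the measure with infinite precision at a fixed scale are not excluded.

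There is, however, a non-local characterization.

**Theorem C.** *For a measure $\mu$ on $\mathbb R^n$, the following are equivalent.*

1. *$\mu$ is $m$-rectifiable.*
2. *$\mu=f_\#(g\mathcal L^m)$ for some $f\in C^1(\mathbb R^m;\mathbb R^n)$ and $0\le g\in L^1(\mathbb R^m)$.*
3. *$\mu\ll f_\#\mathcal L^m$ for some $f\in BV_{\rm loc}(\mathbb R^m;\mathbb R^n)$.*
4. *$\mu$ is the orthogonal projection of a measure on $\mathbb R^{n+m}$ whose $m$-density exists and is positive and finite almost everywhere.*

Finally, we give a sufficient and a necessary pointwise condition that differ only by a flatness factor. For a closed set $K\subset\mathbb R^n$ and $x\in K$, let
$$\eta_K(x,r)=\frac1r\inf_{|e|=1}\ \sup_{0\le s\le r}\operatorname{dist}(x+se,K)\in[0,1].$$

**Theorem D.** *(a) If $\mu$ is a measure on a complete separable metric space, then its restriction to*
$$\mathcal W=\Big\{x:\int_0^1\mu(B(x,r))^{-1/m}\,dr<\infty\Big\}$$
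*is $m$-rectifiable.*

*(b) If $\mu$ is $m$-rectifiable and carried by a closed set $K\subset\mathbb R^n$, then*
$$\int_0^1\eta_K(x,r)^2\,\mu(B(x,r))^{-1/m}\,dr<\infty\quad\text{for $\mu$-a.e. }x.$$

Suppose that $\liminf_{r\to0}\eta_K(x,r)>0$ on $K$, as holds for uniformly disconnected sets. Theorem D then shows that the rectifiable part of *every* measure $\mu$ on $K$ is exactly $\mu|_{\mathcal W}$. In particular, the condition $\mu(B(x,r))\gtrsim r^m\log^b(1/r)$ forces rectifiability if $b>m$, but not if $b=m$. For certain homogeneous spaces, the integral in (a) appears in work of Altaf and Csörnyei [AC].

## 2. Rectifiable measures are images of Lebesgue measure

A singular rectifiable measure may live on the image of a null set. The next lemma removes this difficulty. It combines Brenier's theorem with Minty's parametrization of monotone maps [Mi]. The same parametrization, in the form of proximal maps, is used in [G].

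**Lemma 1.** *Let $\mu$ be an $m$-rectifiable measure on a complete separable metric space $K$. There are countably many compact sets $F_i\subset\mathbb R^m$ and Lipschitz maps $f_i:F_i\to K$ such that the measures $\lambda_i=(f_i)_\#(\mathcal L^m|_{F_i})$ satisfy $\lambda_i\le C_i\mu$ and $\mu\ll\sum_i\lambda_i$.*

*Proof.* We may assume that $\mu$ is a probability measure carried by $f_0(E)$, with $E\subset\mathbb R^m$ compact and $f_0$ Lipschitz. Then $\mu=(f_0)_\#\pi$ for a probability measure $\pi$ on $E$ [M, Theorem 1.20].

By Brenier's theorem [Br], there is a convex function $\psi$ whose gradient pushes $\mathcal L^m|_{[0,1]^m}$ to $\pi$. Let $U\subset(0,1)^m$ be a Borel set of full measure on which $\nabla\psi$ exists and lies in $E$. Put $\Psi(t)=t+\nabla\psi(t)$. Since $\nabla\psi$ is monotone,
$$|\Psi(t)-\Psi(s)|^2\ge|t-s|^2+|\nabla\psi(t)-\nabla\psi(s)|^2\qquad(s,t\in U).$$
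So $\Psi$ is injective, and both $\Psi^{-1}$ and $\nabla\psi\circ\Psi^{-1}$ are 1-Lipschitz on the bounded Borel set $F=\Psi(U)$.

The map $f=f_0\circ\nabla\psi\circ\Psi^{-1}$ is therefore Lipschitz. Since $\Psi$ does not decrease Lebesgue measure, $\lambda=f_\#(\mathcal L^m|_F)$ satisfies $\lambda\ge\mu$. Write $\mu=u\lambda$. Up to a null set, exhaust $\{u\circ f>0\}$ by compact sets $F_i$ on which $u\circ f$ has a positive lower bound, and take $f_i=f|_{F_i}$. ∎

*Proof of Theorem C.* We use two Lusin-type theorems [EG, §6.6]. Outside a set of arbitrarily small measure, a Lipschitz map agrees with a $C^1$ map, and a $BV$ map agrees with a Lipschitz map.

Assume (1). After subdividing the sets in Lemma 1, we may suppose that each $f_i$ extends to a compactly supported $C^1$ map. Translate the domains so that the supports are disjoint and locally finite, and let $f=\sum f_i$. If $\gamma$ is Gaussian measure, then $\mu=u\,f_\#\gamma$ for some density $u$. Thus $\mu=f_\#((u\circ f)\gamma)$, which is (2).

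Clearly (2) implies (3), and the second Lusin theorem shows that (3) implies (1).

Given (2), push $g\mathcal L^m$ forward by $t\mapsto(f(t),t)$. The result is an absolutely continuous measure on a $C^1$ submanifold, so (4) holds. Finally, a measure with the density property in (4) is $m$-rectifiable by Preiss' theorem, and hence so is its projection. ∎

## 3. An obstruction to rectifiability

Let $d\ell$ be the natural measure on axis-parallel lines in $\mathbb R^m$, summed over the $m$ directions. The Loomis–Whitney inequality [LW] gives, for bounded Borel sets $G\subset\mathbb R^m$,
$$|G|^{1-1/m}\le\int\mathbf 1\{\mathcal H^1(G\cap\ell)>0\}\,d\ell.\tag{1}$$

**Lemma 2.** *Let $\nu$ be a measure on a compact metric space $(K,d)$. For $k$ in a countable set, let $\pi_k$ be a Borel function on $K\times[0,1]$ with countably many values. Call the level sets of $\pi_k(\cdot,\xi)$ cells. Suppose that these cells have measure at most $P_k$, and that there are $r_k>0$ with*
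$$\sum_k r_k\,\big|\{\xi:\pi_k(x,\xi)\ne\pi_k(x',\xi)\}\big|\le C\,d(x,x')\qquad(x,x'\in K).\tag{2}$$
*If $\sum r_k<\infty$ and $\sum r_kP_k^{-1/m}=\infty$, then $\nu$ is purely $m$-unrectifiable.*

*Proof.* Otherwise Lemma 1 gives a compact set $F$ with $|F|>0$ and a Lipschitz map $f:F\to K$ with $f_\#(\mathcal L^m|_F)\le C_0\nu$. Let $n_k(\ell,\xi)$ be the number of cells $A$ with $\mathcal H^1(\ell\cap f^{-1}A)>0$. Summing (1) over the cells gives
$$|F|\,(C_0P_k)^{-1/m}\le\sum_A|f^{-1}A|^{1-1/m}\le\int n_k(\ell,\xi)\,d\ell.\tag{3}$$

Fix $\ell$ with $\mathcal H^1(F\cap\ell)>0$. Order a finite subset of $F\cap\ell$ along $\ell$. The number of cells that its image meets is at most one plus the number of consecutive pairs sent to different cells. By (2), this number, integrated in $\xi$ and summed with weights $r_k$, is at most
$$C_1=\sum_k r_k+C\operatorname{Lip}(f)\operatorname{diam}F.$$

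Apply this to initial segments of an independent uniform sequence in $F\cap\ell$. Almost surely, each cell counted by $n_k(\ell,\xi)$ is eventually hit. Monotone convergence gives $\sum_kr_k\int n_k(\ell,\xi)\,d\xi\le C_1$. The lines meeting $F$ have finite measure, so (3) implies $\sum r_kP_k^{-1/m}<\infty$, a contradiction. ∎

## 4. Proof of Theorem A

Here is the idea for $m=2$. At small scales, both measures look alternately like a plane and like the product of a line with a four-corner Cantor set. Each time the product reappears, the slope of the line has changed by $\pm\delta_j$.

For $\mu$, the sign is constant on stripes transverse to the previous lines, and the new lines join into rectifiable curves. For $\nu$, the stripes are parallel to the previous lines, and the new lines do not join in this way. This is the familiar distinction between compatible and incompatible laminates. The stripes occur at a scale where both measures look flat, so blow-ups do not detect them.

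### 4.1. Construction

We may assume that $n=m+1$ and $\omega(r)\le r$. Put $\theta=1/(2m)$ and $L_j=\lceil4^jj^{-1-\theta}\rceil$. Let $\delta_j$ be the largest power of $2$ not exceeding $j^{-1/2-\theta}$. Then
$$\sum_j L_j4^{-j}<\infty,\qquad\sum_j\delta_j^2<\infty,\qquad\sum_j\big((L_j4^{-j})^{m-1}\delta_{j+1}\big)^{1/m}=\infty,\tag{4}$$
since the terms of the last series are comparable to $1/j$.

Choose integers $0=q_0<e_1<p_1<q_1<e_2<\cdots$ with $q_j=p_j+L_j+1$, and write
$$w_j=4^{-e_j},\qquad a_j=4^{-p_j},\qquad h_j=4^{-q_j}.$$
Inductively, take first $e_j$ and then $p_j$ so large that
$$100\,w_j\le\omega(4^{-j}h_{j-1}),\qquad100\,a_j\le\omega(4^{-j}w_j).\tag{5}$$
Since $\delta_j\ge4^{-j}$, it follows that $\delta_jw_j\in a_j\mathbb Z$ and $2w_j/\delta_j\le h_{j-1}$.

Let $(y,z)=\sum_{k\ge1}4^{-k}(y_k,z_k)$, where the digit pairs are independent and uniform on the following sets:

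* $\{0,1,2,3\}\times\{0\}$ if $q_{j-1}<k\le p_j$ (*flat positions*);
* $\{0,2\}^2$ if $p_j<k<q_j$ (the $L_j$ *split positions of block $j$*);
* $\{(0,0)\}$ if $k=q_j$.

Independently, let $t$ be uniform on $[0,1]$ and $x$ uniform on $[0,1]^{m-2}$. Define
$$\sigma_j(u)=(-1)^{\lfloor u/w_j\rfloor},\qquad\langle u\rangle_j=u-a_j\lfloor u/a_j\rfloor,\qquad\varphi_j(u)=\operatorname{dist}(u,2w_j\mathbb Z).$$
Thus $\varphi_j'=\sigma_j$ almost everywhere. Let $\mu$ and $\nu$ be the laws of
$$X=\Big(t,\ \ y+\sum_j\langle\sigma_j(t)\,\delta_jt\rangle_j,\ \ z,\ \ x\Big),$$
$$Y=\Big(t,\ \ y+\sum_j\langle\sigma_j(y)\,\delta_jt\rangle_j,\ \ z+\sum_j(1-\sigma_j(y))a_j,\ \ x\Big).$$
The coupling needed for assertion (3) is chosen in §4.4.

By (5) and Borel–Cantelli, almost surely, for all large $j$,
$$\operatorname{dist}(t,w_j\mathbb Z)\ge2^{-j}w_j,\quad\operatorname{dist}(y,w_j\mathbb Z)\ge2^{-j}w_j,\quad\operatorname{dist}(y,h_j\mathbb Z)\ge2^{-j}h_j.\tag{6}$$

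All base-4 digits of the third coordinates $X_3$ and $Y_3$ lie in $\{0,2\}$. We will use repeatedly that two such numbers at distance at most $4^{-k}$ have the same first $k$ digits.

### 4.2. The measure $\mu$ is rectifiable

We first show that the set $E$ of possible values of $(y,z)$ lies on a rectifiable curve. We build increasing connected finite unions of segments. The $k$th union will contain $v+[0,4^{-k}]\times\{0\}$ for every possible $k$-digit truncation $v$ of $(y,z)$.

Start with $[0,1]\times\{0\}$. Additions are needed only at split positions. At a split position $k$ of block $j$, there are $4^{k-j}$ truncations $v$ with $k-1$ digits. For each of them, add
$$v+\{0\}\times[0,2\cdot4^{-k}]\quad\text{and}\quad v+[0,4^{1-k}]\times\{2\cdot4^{-k}\}.$$
The total length never exceeds $1+6\sum L_j4^{-j}$. These unions therefore have uniformly Lipschitz parametrizations. By Arzelà–Ascoli, $\{0\}\times E$ lies on a rectifiable curve $\Gamma_1\subset\mathbb R^3$.

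The functions $\sigma_j$ are orthonormal on $[0,1]$. By (4), the function $g=\sum\delta_j\varphi_j$ belongs to $W^{1,2}(0,1)$. Hence $\Gamma_2=\{(t,g(t),0):0\le t\le1\}$ is a rectifiable curve, and
$$\Sigma=(\Gamma_1+\Gamma_2)\times[0,1]^{m-2}$$
is a Lipschitz image of $[0,1]^m$.

Since $\varphi_j(t)-\sigma_j(t)t\in2w_j\mathbb Z$ and $\delta_jw_j\in a_j\mathbb Z$, we have
$$\langle\sigma_j(t)\delta_jt\rangle_j=\delta_j\varphi_j(t)-b_j,\qquad b_j\in a_j\mathbb Z\cap[0,w_j].$$
By (6), almost surely there is $J$ such that $y\bmod h_{j-1}\ge w_j$ for all $j\ge J$. For these $j$, subtracting $b_j$ from $y$ changes only digits at the flat positions $q_{j-1}<k\le p_j$. Therefore $(y-\sum_{j\ge J}b_j,\,z)\in E$.

It follows that $X$ lies in a translate of $\Sigma$ by a dyadic rational in the second coordinate. So $\mu$ is $m$-rectifiable.

### 4.3. The measure $\nu$ is purely unrectifiable

In this subsection write $\sigma_j=\sigma_j(y)$ and $s_j=\sum_{i\le j}\sigma_i\delta_i$. The signs are independent and symmetric, so $\sup_j|s_j|<\infty$ almost surely. Fix $S$, and consider only samples in the event $\Omega_S=\{\sup_j|s_j|\le S\}$. It suffices to show that $\nu_S=Y_\#(\mathbb P|_{\Omega_S})$ is purely unrectifiable.

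Primes refer to a second sample in $\Omega_S$, and $D=(1+S)|Y-Y'|$.

**Step 1: transverse labels.** Put
$$V_j=y-\sum_{i\le j}a_i\lfloor\sigma_i\delta_it/a_i\rfloor.$$
Then $V_j\equiv y\pmod{a_j}$ and $0\le Y_2-s_jt-V_j\le2a_{j+1}$. Consequently,
$$s_j=s_j'\quad\Longrightarrow\quad|V_j-V_j'|\le D+2a_{j+1}.\tag{7}$$

For a split position $k$ of block $j$, let $\kappa_k$ consist of the first $k$ digits of $Y_3$ and the integer $\lfloor4^kV_j\rfloor$. These digits determine $\sigma_1,\dots,\sigma_j$ and $z_1,\dots,z_k$. We claim that
$$D<\tfrac12\,4^{-k}\quad\Longrightarrow\quad\kappa_k=\kappa_k'.\tag{8}$$
Indeed, the digits agree, so (7) gives $|V_j-V_j'|<4^{-k}$. The integers $\lfloor4^kV_j\rfloor$ and $\lfloor4^kV_j'\rfloor$ are both even, so they are equal.

**Step 2: a locally constant substitute for $t$.** Let $i=j+1$ and $N=\lfloor V_j/w_i\rfloor$. Since $a_j\in2w_i\mathbb Z$, we have $(-1)^N=\sigma_i$. On $[Nw_i,(N+1)w_i]$ we can thus write $\varphi_i(u)=\sigma_iu+c_{i,N}$. Define
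$$T_j=-\delta_i^{-1}\big(\sigma_ia_i\lfloor V_i/a_i\rfloor+c_{i,N}\big).$$
The number $a_i\lfloor V_i/a_i\rfloor$ differs from $V_j-\sigma_i\delta_it$ by at most $a_i$. Hence
$$|\delta_iT_j-\delta_it+\varphi_i(V_j)|\le a_i.\tag{9}$$
In particular, $|T_j-t|\le2w_i/\delta_i\le h_j$.

Suppose that $D<a_i/8$. By (8) with $k=p_i+1$, the two samples have the same signs up to index $i$ and the same value of $\lfloor V_i/a_i\rfloor$. By (7), $|V_j-V_j'|<w_i$. Since $N$ and $N'$ have the same parity, $N=N'$. Thus $T_j=T_j'$.

Suppose instead that $a_i/8\le D<a_j/8$. Then $s_j=s_j'$ by (8). Now (7) and (9) give $\delta_i|T_j-T_j'|\le2D+4a_i\le34D$. Together, the two cases show that
$$|T_j-T_j'|\le\frac{34D}{\delta_{j+1}}\,\mathbf 1\{D\ge a_{j+1}/8\}\qquad\text{whenever }D<a_j/8.\tag{10}$$

By (8) and (10), $\kappa_k$ and $T_j$ are well-defined, locally constant functions on $Y(\Omega_S)$.

**Step 3: the partitions.** For a split position $k$ of block $j$, put $r_k=4^{-k}$ and
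$$\pi_k(Y,\xi)=\Big(\kappa_k,\ \ \Big\lfloor\frac{4^k\delta_{j+1}T_j}{L_j}+\xi\Big\rfloor,\ \ \big(\lfloor4^{k-j}x_l+\xi\rfloor\big)_{l\le m-2}\Big).$$

We verify (2). The terms with $4^{-k}\le2D$ contribute at most $3D$. For every other term, $\kappa_k=\kappa_k'$ and $D<a_j/8$.

By (10), the second entry then differs with probability at most $34D\,4^k/L_j$. It can differ only if $a_{j+1}/8\le D<a_j/8$, which holds for at most one $j$. Its total contribution is therefore at most $34D$. The remaining entries contribute at most $(m-2)D\sum_jL_j4^{-j}$. This proves (2).

Next we bound the mass of a cell. Since $|T_j-t|\le h_j$, a cell confines $t$ to an interval of length $3\cdot4^{-k}L_j/\delta_{j+1}$. It confines each $x_l$ to an interval of length $4^{j-k}$. It also fixes $\sigma_1,\dots,\sigma_j$, so for each given $t$ it fixes $V_j-y$, and hence the first $k$ digit pairs of $(y,z)$. These digits have probability at most $4^{j-1-k}$. We may therefore take
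$$P_k=4^{-mk}\,4^{(m-1)j}L_j/\delta_{j+1}.$$
By (4),
$$\sum_kr_kP_k^{-1/m}=\sum_j\big((L_j4^{-j})^{m-1}\delta_{j+1}\big)^{1/m}=\infty.$$

Lemma 2 applies on every compact subset of the analytic set $Y(\Omega_S)$. By inner regularity, $\nu_S$ is purely $m$-unrectifiable.

### 4.4. The blow-ups agree

We use the same $x$ in both points. By Fubini, it suffices to treat the first three coordinates.

Let $G_j\subset\mathbb R^2$ be the union of the segments
$$(Na_j,0)+\sum_{p_j<k\le q_j}4^{-k}(y_k,z_k)+[0,h_j]\times\{0\},$$
over all $N\in\mathbb Z$ and all allowed digits. Put $\Pi_j=4^j\mathcal H^1|_{G_j}$. Let $M_j(s,u_0,v_0)$ be the image of $\mathcal L^1\otimes\Pi_j$ under
$$(\tau,u,v)\mapsto(\tau,\ u-u_0+s\tau,\ v-v_0).$$
It depends on $u_0$ only modulo $a_j$. Write $\bar z_j=\sum_{p_j<k\le q_j}4^{-k}z_k$.

**Lemma 3.** *Let $(Z,\lambda,\sigma_i)$ be either $(X,\mu,\sigma_i(t))$ or $(Y,\nu,\sigma_i(y))$, and put $s_j=\sum_{i\le j}\sigma_i\delta_i$. Suppose that $j$ is large, (6) holds, and $r\le4^{-j}w_j$. Then $M=M_j(s_j,y,\bar z_j)$ satisfies*
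$$M(B(0,r))\le1,\qquad d_r(\lambda_Z,M)\le20a_{j+1}.$$

*Proof.* Modify the construction by replacing all digits after position $p_{j+1}$ with independent flat digits and deleting all terms with index greater than $j$ from the sums defining $Z$. Call the resulting law $\lambda^j$. The modification moves each point by at most $10a_{j+1}$.

Freeze the signs $\sigma_i$ of the given sample. Put $H(t')=\sum_{i\le j}\langle\sigma_i\delta_it'\rangle_i$. Let $c=0$ for $X$, and $c=\sum_{i\le j}(1-\sigma_i)a_i$ for $Y$. The point
$$Z^*=\Big(t,\ y+H(t),\ c+\sum_{k\le q_j}4^{-k}z_k\Big)$$
is within $10a_{j+1}$ of $Z$. It suffices to prove that $(\lambda^j)_{Z^*}=M$ on $B(0,r)$.

Let $I$ and $I'$ be the components of $\mathbb R\setminus w_j\mathbb Z$ containing $t$ and $y$. Consider a modified sample $(t',y',z')$ whose image lies in $B(Z^*,r)$. By (6), $t'\in I$. Since $r<h_{j-1}$, the third coordinates agree in their first $q_{j-1}$ digits. So the same holds for $z$ and $z'$, and in both cases the signs with index less than $j$ agree.

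For $i<j$, the jumps of $\langle\sigma_i\delta_i\,\cdot\,\rangle_i$ lie in $(a_i/\delta_i)\mathbb Z\subset w_j\mathbb Z$. These functions are therefore affine on $I$. Comparing second coordinates gives
$$|y'-y|\le jr+a_j<2^{-j}w_j.\tag{11}$$
Hence $y'\in I'$, and the $j$th signs agree as well.

Thus only samples with $t'\in I$, $y'\in I'$ and the prescribed first $q_{j-1}$ digits of $z'$ contribute. These samples are distributed according to a vertical translate of $\mathcal L^1\otimes\Pi_j$, restricted to $I\times I'\times\mathbb R$. They are mapped to $(t',y'+H(t'),z'+c)$. By the estimate in (11), removing the restriction to $I'$ changes nothing in $B(Z^*,r)$. Finally,
$$H(t')\equiv H(t)+s_j(t'-t)\pmod{a_j}\qquad(t'\in I),$$
and $\Pi_j$ is horizontally $a_j$-periodic. This proves the required identity. ∎

We now define the coupling. Obtain $(\hat t,\hat y)$ from $(t,y)$ by exchanging the $e_j$th base-4 digits of $t$ and $y$, for every $j$. This preserves the law of $(t,y,z)$. Use the points
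$$X=X(t,y,z),\qquad Y=Y(\hat t,\hat y,z).$$
Since $\sigma_j(\hat y)=\sigma_j(t)$, they have the same slopes $s_j$. Almost surely, both samples satisfy (6) for all large $j$.

Given a small $r$, choose $j$ with $4^{-j-1}w_{j+1}<r\le4^{-j}w_j$. Put $M=M_j(s_j,y,\bar z_j)$ and $\hat M=M_j(s_j,\hat y,\bar z_j)$. Lemma 3 and (5) give
$$d_r(\mu_X,\nu_Y)\le40a_{j+1}+d_r(M,\hat M)\le\tfrac12\omega(r)+d_r(M,\hat M).$$

* Suppose $r\ge4^{-j-1}h_j$. Modulo $a_j$, the numbers $y$ and $\hat y$ differ by at most $4w_{j+1}$. So $\hat M$ is a translate of $M$ by at most this distance. The mass bounds in Lemma 3, together with (5), give $d_r(M,\hat M)\le8w_{j+1}\le\omega(r)/2$.
* Suppose $r<4^{-j-1}h_j$. Distinct heights in $G_j$ differ by at least $h_j$, and $|s_j|\le j$. By (6), each model meets $B(0,r)$ only in the interior of one strip. On this ball, both models equal $4^j$ times area on $\mathbb R^2\times\{0\}$. Hence $d_r(M,\hat M)=0$.

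This completes the proof of Theorem A. ∎

### 4.5. Proof of Corollary B

Let $\mathcal M_k$ be the set of probability measures $\alpha$ on $[-2,2]^n$ such that $\alpha(B(0,r))\ge r^{n+1}/k$ for all $0<r\le1$. This set is weakly compact.

There is $\tau_k>0$ such that any $\alpha,\beta\in\mathcal M_k$ with $d_{2\rho_k}(\alpha,\beta)\le\tau_k$ satisfy $\operatorname{dist}(\Phi_k(\alpha),\Phi_k(\beta))\le\varepsilon_k$. Otherwise, a limit of counterexamples would give two measures that agree on $B(0,\rho_k)$ but have different values of $\Phi_k$.

Apply Theorem A with
$$\omega(r)=\min\big(\{1\}\cup\{\tau_k:2\rho_k\ge r\}\big).$$
Every measure on $\mathbb R^n$ has upper local dimension at most $n$ almost everywhere. So, almost surely, $\mu_X,\nu_Y\in\mathcal M_k$ for all large $k$. The conclusion follows. ∎

**Remark (dyadic criteria).** Regard a dyadic coefficient, such as a term of the Jones functions in [BS1, BS2], as a function of the position $u\in[0,1]^n$ of the grid relative to the base point. Almost every grid has cube boundaries of measure zero. The coefficient is therefore a local statistic with values in $L^0([0,1]^n)$, metrized by convergence in measure.

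Take $\varepsilon_k$ to decrease rapidly. By Borel–Cantelli, the coefficients at $X$ and $Y$ then differ by summable errors for almost every $u$. By Fubini, if the dyadic Jones function is finite almost everywhere for all translates of $\mu$, then the same holds for almost every translate of $\nu$. Density conditions can be included among the statistics at the same time.

## 5. Proof of Theorem D

### 5.1. Sufficiency

Normalize $\mu$ to have mass one. As in the theory of majorizing measures [Be], we index scales by mass:
$$r_k(x)=\min\{r\ge0:\mu(B(x,r))\ge4^{-mk}\},\qquad k\ge1.$$
These functions are 1-Lipschitz, nonincreasing in $k$, and positive away from atoms. Moreover,
$$\sum_k4^k\min(r_k(x),1)\le\frac43\int_0^1\mu(B(x,r))^{-1/m}\,dr.$$
Thus $\sum_k4^kr_k<\infty$ on $\mathcal W$. Atoms are rectifiable, so it suffices to treat a compact set $A$ of positive measure that contains no atoms and on which $\sum_k4^kr_k\le M$.

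**Step 1: nets.** Fix $k$, and say that $y$ *covers* $x$ if $d(x,y)<4r_k(x)$. Repeatedly select an uncovered point of $A$ that minimizes $r_k$. Distinct selected points satisfy
$$d(y,y')\ge4\max(r_k(y),r_k(y')).$$
The balls $B_y=B(y,r_k(y))$ are disjoint and have mass at least $4^{-mk}$. So the process stops, at a set $\mathcal N_k$ of at most $4^{mk}$ points. Each $x\in A$ is covered by some $y'\in\mathcal N_k$ with $r_k(y')\le r_k(x)$. Consequently,
$$x\in A,\quad y\in\mathcal N_k,\quad d(x,y)\le2r_k(y)\quad\Longrightarrow\quad r_k(y)\le2r_k(x).\tag{12}$$
Indeed, otherwise $y'\ne y$ and $d(y,y')<4r_k(y)$.

Treat the sets $\mathcal N_k$ as disjoint levels of a forest. For $k\ge2$, the parent of $y\in\mathcal N_k$ is a nearest point of $\mathcal N_{k-1}$. Its distance $l(y)$ from $y$ is at most $4r_{k-1}(y)$. On $\mathcal N_1$, set $l(y)=\operatorname{diam}A$.

Let $z$ be any point of the space, and let $x$ be a nearest point of $A$ to $z$. If $z\in B_y$ with $y\in\mathcal N_k$ and $k\ge2$, then $d(x,y)\le2r_k(y)$. By (12), $r_{k-1}(y)\le5r_{k-1}(x)$. Hence
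$$\sum_{k\ge2}\sum_{y\in\mathcal N_k}4^kl(y)\mathbf 1_{B_y}(z)\le80M.$$
Integrating in $z$ gives
$$\sum_{k\ge2}\sum_{y\in\mathcal N_k}4^{-(m-1)k}l(y)\le80M.\tag{13}$$

**Step 2: masses.** Fix a depth $N$. For $x\in A$, choose measurably a nearest point $y_N(x)\in\mathcal N_N$. Let $y_k(x)$ be its ancestors, and put $D_k=d(x,y_k(x))$. Then
$$l(y_k)\le D_k+4r_{k-1}(x),\qquad D_{k-1}\le2D_k+4r_{k-1}(x),\qquad D_N\le4r_N(x).$$
The last two inequalities give $\sum_k4^kD_k\le8M$. The first then gives $\sum_{k=2}^N4^kl(y_k)\le24M$.

For $y\in\mathcal N_k$, let $p(y)=\mu\{x\in A:y_k(x)=y\}/\mu(A)$. Since $p^{1-1/m}\le4^{-(m-1)k}+4^kp$, the preceding bound and (13) yield
$$\sum_{k\le N}\sum_{y\in\mathcal N_k}l(y)\,p(y)^{1-1/m}\le104M+4^m\operatorname{diam}A.\tag{14}$$

**Step 3: parametrization.** Partition $[0,1)$ into nested intervals of lengths $p(y)$, following the forest. Interleaving binary digits defines a measure-preserving map $[0,1)^m\to[0,1)$. Let $\Omega_y$ be the preimage of the interval assigned to $y$.

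Up to a null set, $\Omega_y$ is a union of dyadic cubes of volume at most $p(y)$, with at most $2^{m+1}$ cubes of each size. Its perimeter is therefore at most $C_mp(y)^{1-1/m}$. By (14), the measure $\varsigma=\sum_yl(y)|D\mathbf 1_{\Omega_y}|$ has mass bounded independently of $N$.

Define $f_N=y$ on $\Omega_y$ for $y\in\mathcal N_N$. For $s,t$ outside a null set,
$$d(f_N(s),f_N(t))\le\sum_yl(y)\,|\mathbf 1_{\Omega_y}(s)-\mathbf 1_{\Omega_y}(t)|\le C_m|s-t|\big(\varsigma^*(s)+\varsigma^*(t)\big),$$
where $\varsigma^*$ is the Hardy–Littlewood maximal function of $\varsigma$. The second inequality is the usual pointwise estimate for $BV$ maps, obtained by telescoping the Poincaré inequality. Its constant does not depend on the number of terms, because the Poincaré inequalities can be summed first.

Fix $\varepsilon>0$. By the weak type $(1,1)$ inequality, there are compact sets $E_N\subset[0,1]^m$ with $|E_N|\ge1-\varepsilon$ on which the maps $f_N$ are uniformly Lipschitz. The $4^{1-N}M$-neighborhood of $f_N(E_N)$ contains a subset of $A$ of measure at least $(1-\varepsilon)\mu(A)$.

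Take a subsequential Hausdorff limit of the graphs of $f_N|_{E_N}$ in $[0,1]^m\times A$. It is the graph of a Lipschitz map whose image lies in $A$ and has measure at least $(1-\varepsilon)\mu(A)$. Letting $\varepsilon\to0$ proves (a). ∎

### 5.2. Necessity

We use the Jones–Okikiolu theorem [J, O] in the form given in [BS1, §2]. If $\Gamma\subset\mathbb R^n$ is a rectifiable curve and $a>3$, then
$$\sum_{Q\text{ dyadic}}\beta_\Gamma(aQ)^2\operatorname{diam}Q\le C(n,a)\,\mathcal H^1(\Gamma).\tag{15}$$
Here $\beta_\Gamma(aQ)\operatorname{diam}(aQ)$ is the least radius of a tube about a line that contains $\Gamma\cap aQ$.

By Lemma 1, it suffices to prove that
$$I=\int_F\int_0^1\eta_K(f(t),r)^2\,\mu(B(f(t),r))^{-1/m}\,dr\,dt<\infty$$
whenever $F$ is compact, $f:F\to K$ is Lipschitz, and $f_\#(\mathcal L^m|_F)\le C\mu$.

For half-open dyadic cubes $Q$ of side at most one, put $F_Q=f^{-1}(Q)$ and
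$$g_Q(t)=\sup\{\eta_K(f(t),r)^2:\operatorname{diam}Q\le r\le2\operatorname{diam}Q\}.$$
For $t\in F_Q$ and these radii, $\mu(B(f(t),r))\ge|F_Q|/C$. Ignoring cubes with $|F_Q|=0$ and using (1), we obtain
$$\begin{aligned}
I&\lesssim\sum_Q\operatorname{diam}Q\;|F_Q|^{-1/m}\int_{F_Q}g_Q\\
&\le\sum_Q\operatorname{diam}Q\int_0^1|F_Q\cap\{g_Q>s\}|^{1-1/m}\,ds\\
&\le\int\sum_Q\operatorname{diam}Q\ \sup_{F_Q\cap\ell}g_Q\ d\ell.
\end{aligned}$$
It remains to bound the last integrand uniformly over lines $\ell$ meeting $F$.

Extend $f|_{F\cap\ell}$ affinely across its bounded gaps, and append a final segment of length $5\sqrt n$. This gives a parametrized curve $\Gamma$ of length at most $\operatorname{Lip}(f)\operatorname{diam}F+5\sqrt n$. Let $\mathcal G$ be the family of added segments, and write $|G|$ for the length of $G\in\mathcal G$.

Let $t\in F_Q\cap\ell$ and $\operatorname{diam}Q\le r\le2\operatorname{diam}Q$. Follow $\Gamma$ from $f(t)$ until it first reaches distance $r$ from $f(t)$. The final segment ensures that this happens. The resulting arc lies in $aQ$, where $a=1+4\sqrt n$.

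By connectedness, each point of the chord of this arc is within $2\beta_\Gamma(aQ)\operatorname{diam}(aQ)$ of the arc. Each point of the arc lies either in $K$ or on a segment of $\mathcal G$ whose initial point lies in $K$ and on the arc. Therefore
$$g_Q(t)\lesssim\beta_\Gamma(aQ)^2+\sum_{G\in\mathcal G\text{ starting in }aQ}\min\Big(1,\frac{|G|}{\operatorname{diam}Q}\Big)^2.$$

Multiply by $\operatorname{diam}Q$ and sum over $Q$. The first terms are controlled by (15). Each $G$ occurs for boundedly many cubes of each generation, so it contributes at most $C\sum_k2^{-k}\min(1,2^k|G|)^2\lesssim|G|$. The total is bounded by a constant times the length of the curve. This proves (b). ∎
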